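\documentclass{amsart}
\usepackage{mathtools,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\DeclareMathOperator{\low}{low}

\begin{document}

\title[Trivial Lagrangian intersections that persist]{Topologically trivial Lagrangian intersections need not be removable: a negative answer to Herman's question}
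\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lagrangian intersections, real morsifications, Teissier problem, catastrophe theory}
\subjclass[2020]{58K60, 58K05, 53D12, 14P25, 37J20}

\begin{abstract}
Herman asked whether a topologically trivial critical point of a real analytic function can always be made to disappear in a deformation. Geometrically, he asked whether a Lagrangian intersection with no topological reason to exist can be perturbed away. Gusein-Zade proved that this is so in two variables, and Teissier proposed a strategy for the general case. We show that the answer is negative in every dimension $n\ge4$. Already in four variables, a polynomial which is topologically equivalent to a linear function can force arbitrarily many real critical points on all of its morsifications. For every odd $n\ge5$ we give an explicit topologically trivial cubic form which forces at least $2^{n-8}/\sqrt n$ of its $2^n$ complex critical points to stay real. These cubic singularities can be removed by $C^2$-small but not by $C^3$-small perturbations. We apply the results to fixed points of symplectic maps.
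\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Catastrophe theory describes how a degenerate critical point splits when the function is perturbed. By the work of Golubitsky and Guillemin \cite{GG} and of Offen \cite{Offen}, this is the same as describing how an isolated intersection of two Lagrangian submanifolds splits. It therefore governs the bifurcations of Hamiltonian boundary value problems \cite{MO}. Beyond the range of the classification lists, the first thing one wants to know about such a bifurcation is whether the solution can disappear altogether. Degree theory and local Morse homology give obstructions. All of them vanish for the following germs.

\begin{definition}[topological triviality]
A function germ $f\colon(\R^n,0)\to(\R,0)$ is {\em topologically trivial} if $f\circ H$ is the coordinate function $x_1$ for some germ of a homeomorphism $H\colon(\R^n,0)\to(\R^n,0)$.
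\end{definition}

Herman asked whether a real analytic germ whose level sets form a topologically trivial family has a deformation without real critical points \cite{T1}. The question is also known as the {\em Teissier problem}. For germs of finite Milnor number, Teissier outlined an approach to a positive answer, based on the cancellation of critical points, in the provisional note \cite{T1}. He returned to the question as an open problem in \cite{T2}. The case of two variables is settled; see also \cite{GL} for explicit deformations.

\begin{theorem}[Gusein-Zade \cite{GZ}]\label{thm:GZ}
A topologically trivial analytic germ $(\R^2,0)\to(\R,0)$ of finite Milnor number has a deformation without real critical points.
\end{theorem}

Vassiliev posed a quantitative version \cite[Problem 6B]{V}. Let $\varrho(f)$ be the least number of real critical points of a real morsification of $f$. The Morse--Smale inequalities for the local homology of $f$ bound $\varrho(f)$ from below, and he asked whether this bound is sharp. For a topologically trivial germ the bound is zero.

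We answer both questions in the negative. To keep track of the size of the perturbations we use two notions.

\begin{definition}[removability and persistence]\label{def:pers}
Let $f$ be a smooth function on $\R^n$ with a critical point at $0$.
\begin{itemize}
\item $f$ is {\em $C^l$-removable} if, on some closed ball about $0$, it is a $C^l$-limit of smooth functions without critical points.
\item For $N\ge1$, $f$ is {\em $N$-fold $C^l$-persistent} if for every closed ball $U$ about $0$ the following holds: each smooth function that is sufficiently close to $f$ in $C^l(U)$ has at least $N$ critical points in $U$ or has a degenerate one.
\end{itemize}
\end{definition}

If $f$ is $N$-fold $C^l$-persistent, then every smooth or analytic deformation of $f$ has real critical points near $0$ for all small parameter values, and $\varrho(f)\ge N$.

\begin{theorem}\label{thm:A}
Let $n\ge4$ and let $N$, $l$ be positive integers. There is a real polynomial in $n$ variables with a critical point of finite Milnor number at $0$ which is topologically trivial and $C^l$-removable, but $N$-fold $C^{l'}$-persistent for some $l'$.
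\end{theorem}

In other words, in each dimension $n\ge4$ the number $\varrho$ is unbounded on the topological type of a regular point. In higher dimensions the phenomenon occurs for cubic forms, and it affects a large part of the Milnor number $\mu$, which is the obvious upper bound for $\varrho$.

\begin{theorem}\label{thm:B}
For every odd $n\ge5$ there is a real cubic form in $n$ variables with $\mu=2^n$ which is topologically trivial and $C^2$-removable, but $N$-fold $C^3$-persistent for an integer
\[
N\ge\frac{\mu}{256\sqrt n}.
\]
\end{theorem}

\begin{example}\label{ex:five}
On the hyperplane $x_1+\dots+x_6=0$ in $\R^6$ consider
\[
f=x_1^3+\dots+x_6^3+\e h,\qquad h=x_2x_3x_4+x_3x_1x_5+x_1x_2x_6 .
\]
We will see that for every sufficiently small $\e>0$ this is a counterexample to Herman's question. Here is the idea.

For $\e=0$ the form defines the Segre cubic. It is singular along the ten lines spanned by the vectors with three entries $1$ and three entries $-1$. Representatives are $P_0=(1,1,1,-1,-1,-1)$ and, for $a,b\in\{1,2,3\}$, the vectors $P_{ab}$ obtained from $P_0$ by changing the signs of the entries $a$ and $b+3$. The form $h$ is positive at the $P_{aa}$ and negative at the other seven vectors. These are also the signs of the coefficients in the relation
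\begin{equation}\label{eq:relation}
3\sum_aP_{aa}-\sum_{a\ne b}P_{ab}-P_0=0 .
\end{equation}
Hence every linear form $g\neq0$ has the sign opposite to $h$ at one of the ten vectors, say $P$. The function $t\mapsto\e h(P)t^3+g(P)t$ then has two critical points, and they produce critical points of $f+g$. Quadratic perturbations fail for reasons of parity. On the other hand, the signs of $h$ describe a collapsible simplicial complex, and this makes $f$ topologically trivial.
\end{example}

In general we start from a weighted homogeneous polynomial that is singular along finitely many rays, and we smooth each ray with a prescribed sign. Three difficulties have to be overcome.
\begin{itemize}
\item A perturbation may act on many scales at once. A rescaling argument reduces the problem to polynomial perturbations of lower degree.
\item The signs must be simple enough to give trivial topology, yet no polynomial of lower degree may match them, even approximately. In four variables we achieve this with a particular spanning tree of a cubic grid.
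\item The model in four variables has one nontrivial deformation which preserves all its singular rays, so that the signs do not detect it. We construct it from the root system $D_4$ and show that it has many real critical points of its own.
\end{itemize}

The singular models are classical. They are the Segre cubics (see \cite{Dolgachev}) and Chmutov's Chebyshev surfaces (see \cite{DS}). The use of a linear relation among point evaluations to exclude a sign pattern goes back to Hilbert's construction of nonnegative forms that are not sums of squares \cite{Hilbert}. Our results may also be compared with work on removing zeros of arbitrary maps \cite{CL}, where both the topological hypothesis and the class of perturbations are different. We do not decide Herman's question for $n=3$; see Remark~\ref{rem:three}.

The paper is organised as follows. Section~\ref{sec:triv} gives a criterion for topological triviality and removability, and Section~\ref{sec:pers} a criterion for persistence. We prove Theorem~\ref{thm:B} in Section~\ref{sec:cubic} and Theorem~\ref{thm:A} in Section~\ref{sec:four}. Section~\ref{sec:concl} draws the consequences for Lagrangian intersections and symplectic maps.

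\section{Nodal pairs and topological triviality}\label{sec:triv}

Give the coordinates of $\R^n$ weights $\omega_i\in\{1,2\}$, put $\omega=\max\omega_i$, and fix an integer $d>2\omega$. For a function $F$ we write
\[
\delta_r(x)=(r^{\omega_1}x_1,\dots,r^{\omega_n}x_n),\qquad F^{(r)}=r^{-d}F\circ\delta_r .
\]
Let $S$ be the unit sphere. Every $x\ne0$ is uniquely of the form $\delta_ru$ with $r>0$ and $u\in S$, and we use $(r,u)$ as polar coordinates. A {\em form} is a real weighted homogeneous polynomial, and its degree is the weighted degree.

\begin{definition}[nodal pair]
Let $f_0$ and $h$ be forms of degrees $d$ and $d+e$, where $e\ge0$. The critical points of $f_0|_S$ with value $0$ are called {\em nodes}. The pair $(f_0,h)$ is {\em nodal} if the nodes are nondegenerate critical points of $f_0|_S$ and $h$ vanishes at no critical point of $f_0$ in $\C^n\setminus\{0\}$.
\end{definition}

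By Euler's identity, the nodes are the critical points of $f_0$ that lie on $S$. So each node $p$ has a sign $s(p)=\operatorname{sign}h(p)=\pm1$. We put
\[
f_\e=f_0+\e h,\qquad \varphi_\lambda=(f_0+\lambda h)|_S,
\]
so that $f_\e(\delta_ru)=r^d\varphi_{\e r^e}(u)$.

Near a node $p$ we have $|f_0(u)|\le C|u-p|^2$ and $|\nabla\varphi_0(u)|\ge c|u-p|$ with positive constants $c,C$. Hence, if $\lambda>0$ is small and $|\nabla\varphi_\lambda(u)|\le\lambda$, then either $|\varphi_\lambda(u)|\ge c$, or there is a node $p$ with
\begin{equation}\label{eq:near}
u=p+O(\lambda),\qquad \varphi_\lambda(u)=\lambda h(p)+O(\lambda^2).
\end{equation}
In particular $0$ is a regular value of $\varphi_\lambda$.

\begin{remark}\label{rem:signs}
The same is true, uniformly, along the segment from $h|_S$ to any smooth function with the same signs at the nodes. So for small $\lambda>0$ the isotopy class of the domain $\{\varphi_\lambda\le0\}\subset S$ depends only on $f_0$ and the signs $s(p)$. To determine it we may assume that $h$ is constant near each critical point of $f_0|_S$ which we consider.
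\end{remark}

\begin{proposition}\label{prop:triv}
Let $(f_0,h)$ be a nodal pair such that $\{\varphi_\lambda\le0\}$ is diffeomorphic to a closed disc for small $\lambda>0$. Then, for small $\e>0$, the germ $f_\e$ has finite Milnor number, is topologically trivial, and is $C^l$-removable whenever $l\omega<d$.
\end{proposition}

\begin{proof}
{\em Milnor number.} Let $e>0$. At complex critical points of $f_\e$ near $0$ we have $f_0+\e h=0$ and, by Euler's identity, $df_0+(d+e)\e h=0$. Thus $h=0$ there. If such points accumulated at $0$, their rescalings to the unit sphere of $\C^n$ would accumulate at a critical point of $f_0$ with $h=0$, which is excluded. Now let $e=0$. For small $\e$, a critical point of $f_\e$ on that sphere is close to one of $f_0$, so $h\ne0$ at this point. Then $-\e$ is a critical value of $f_0/h$ on $\{h\ne0\}$, and there are only finitely many of these.

{\em Triviality.} On the half-cylinder $\{\sigma=\log r<0\}\times S$ with the product metric consider
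\[
f^t=r^d\varphi_\lambda(u),\qquad\lambda=\e r^{te},\qquad t\in[0,1].
\]
Then $f^1=f_\e$ and
\begin{equation}\label{eq:radial}
\p_\sigma f^t=r^d(d\,\varphi_\lambda+te\lambda h),\qquad \p_tf^t=r^de\sigma\lambda h .
\end{equation}
The alternative \eqref{eq:near} gives $|\nabla f^t|\ge c'\lambda r^d$ with $c'>0$. So the vector field $-\p_tf^t\,\nabla f^t/|\nabla f^t|^2$ has length $O(|\sigma|)$. Its flow exists for $t\in[0,1]$ and changes $\sigma$ by a bounded factor. The time-one map therefore extends to a homeomorphism of the open unit ball which fixes $0$, and it pulls $f_\e$ back to $f^0=r^d\varphi_\e(u)$.

For small $\lambda>0$, the disc theorem \cite[Ch.~8]{Hirsch} provides a diffeomorphism $\theta$ of $S$, isotopic to the identity, which maps $\{\varphi_\lambda\le0\}$ onto the hemisphere $\{x_1\le0\}$. Then $\varphi_\lambda=\psi\cdot(x_1\circ\theta)$ with a smooth function $\psi>0$. The homeomorphism
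\[
H_\lambda(\delta_ru)=r^d\psi(u)\theta(u),\qquad H_\lambda(0)=0,
\]
of $\R^n$ satisfies $x_1\circ H_\lambda=r^d\varphi_\lambda(u)$. With $\lambda=\e$ this proves triviality.

{\em Removability.} Fix smooth nondecreasing functions $\tau$ and $\chi_0$ with $\tau=\frac12$, $\chi_0=0$ for $r\le\frac12$ and $\tau=r$, $\chi_0=1$ for $r\ge1$. For $\rho,\kappa\in(0,1)$ put
\[
G=\chi(r)\,r^d\varphi_{\lambda(r)}(u),\qquad\chi=\kappa+(1-\kappa)\chi_0,\qquad\lambda(r)=\e\rho^e\tau(r)^e .
\]
For $r\ge1$ this is $f_\e^{(\rho)}$. Let $\frac12\le r\le1$ and let $u$ be a critical point of $\varphi_{\lambda(r)}$. Then
\[
\p_rG=(\chi r^d)'\varphi_\lambda+\chi r^d\lambda'h\ne0 .
\]
Indeed, in the case \eqref{eq:near} the numbers $\varphi_\lambda(u)$ and $h(u)$ have the same sign. In the other case the first term dominates, because $(\chi r^d)'\ge\chi r^d$ and $\lambda'=O(\e)$.

For $r\le\frac12$ we have $G=\kappa\,x_1\circ H$ with $H=H_{\lambda(1/2)}$. On $\R^n\setminus\{0\}$ the map $H$ is a diffeomorphism isotopic to the identity: deform $\psi$ to $1$ and $\theta$ to the identity, and then interpolate the exponents of $r$. By the isotopy extension theorem, some diffeomorphism $\tilde H$ of $\R^n$ agrees with $H$ near $\{r=\frac12\}$. Replace $G$ by $\kappa\,x_1\circ\tilde H$ on $\{r\le\frac12\}$, and choose $\kappa=\kappa(\rho)$ so small that its $C^l$-norm on this set is at most $1$.

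Now $G$ is smooth, has no critical points in $\{r\le1\}$, and is bounded there in $C^l$ uniformly in $\rho$. The function $\rho^dG\circ\delta_{1/\rho}$ equals $f_\e$ for $r\ge\rho$ and has no critical points in the open unit ball. Its $C^l$-distance from $f_\e$ is $O(\rho^{d-l\omega})$.
\end{proof}

\section{A criterion for persistence}\label{sec:pers}

Let $(f_0,h)$ be a nodal pair. Let $\cP$ be the space of sums $g=g_1+\dots+g_{d-1}$ of forms $g_k$ of degree $k$, with a norm of the type $\|g\|=\sum\|g_k\|$. For a smooth function $F$, let $\low F\in\cP$ be the corresponding part of its Taylor series at $0$. The vector fields $\p_i$, together with the fields $x_j\p_i$ for which $\omega_j<\omega_i$, span a space $\mathfrak n$ of affine vector fields. The graded subspace
\[
\cT=\{vf_0\mid v\in\mathfrak n\}\subset\cP
\]
consists of the perturbations that come from changes of coordinates.

Fix small disjoint discs in $S$ about the nodes. Fix $\eta>0$ such that every function within $C^2$-distance $\eta$ of $f_0|_S$ has exactly one critical point in each disc, and this point is nondegenerate.

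\begin{definition}[ridge]
Suppose that $F^{(r)}|_S$ is $\eta$-close to $f_0|_S$ for all $r$ in an interval, and let $u_p(r)$ be its critical point near the node $p$. The curve $r\mapsto\delta_ru_p(r)$ is the {\em ridge} of $F$ at $p$, and $R_{F,p}(r)=F(\delta_ru_p(r))$ is the {\em ridge function}.
\end{definition}

The derivative $R'_{F,p}$ equals the radial derivative $\p_rF$ along the ridge. Its zeros are therefore exactly the critical points of $F$ on the ridge. By \eqref{eq:near} and \eqref{eq:radial}, for small $\e>0$ we have
\begin{equation}\label{eq:outer}
s(p)\,R'_{f_\e,p}(r)>0\qquad(0<r\le1).
\end{equation}
For $G\in f_0+\cP$ the ridges are defined for all large $r$.

\begin{definition}[violated and reversed nodes]
A form $g$ {\em violates} the node $p$ if $s(p)g(p)<0$. A polynomial $G\in f_0+\cP$ {\em reverses} $p$ if $s(p)R'_{G,p}(r)<0$ for all large $r$.
\end{definition}

\begin{lemma}\label{lem:ridge}
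Suppose that the ridge functions of $G\in f_0+\cP$ are constant for large $r$, as they are for $G=f_0$. Let $g\in\cP$ have top component $g_k\ne0$. Then $G+g$ reverses every node that $g_k$ violates.
\end{lemma}

\begin{proof}
Let $u_t$ be the critical point of $(G+tg)^{(r)}|_S$ near $p$. It depends analytically on $t$ and on $1/r$ near $1/r=0$, where it equals $p$. Differentiating the critical value with respect to $t$ gives
\[
R_{G+g,p}(r)-R_{G,p}(r)=\int_0^1g(\delta_ru_t)\,\dd t=r^k\bigl(g_k(p)+O(1/r)\bigr).
\]
The bracket is a convergent power series in $1/r$, so we may differentiate with respect to $r$. Since $k\ge1$, the claim follows.
\end{proof}

\begin{proposition}\label{prop:pers}
Let $\cC$ be a graded complement of $\cT$ in $\cP$ and let $N\ge1$. Suppose that every $G\in f_0+\cC$ other than $f_0$ reverses at least $N$ nodes or has at least $N$ nondegenerate real critical points. Then $f_\e$ is $N$-fold $C^d$-persistent for all small $\e>0$.
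\end{proposition}

\begin{proof}
Suppose not. Then there are $\e_\nu\to0$ and balls $U_\nu$ such that $f_{\e_\nu}$ is a $C^d(U_\nu)$-limit of functions $F$ with fewer than $N$ critical points, all nondegenerate.

{\em Normalisation.} Fix a large $\nu$. Let $\Psi_F\colon\mathfrak n\to\cT$, defined near $0$, send $v$ to the $\cT$-component of $\low(F\circ(\mathrm{id}+v))$. For $F=f_{\e_\nu}$ this map vanishes at $0$. Its derivative there is close to $v\mapsto vf_0$ and hence surjective. Only derivatives of order less than $d$ enter $\low$, so $\Psi_F$ depends continuously in $C^1$ on $F\in C^d$. By the implicit function theorem, $\Psi_F$ has a zero which tends to $0$ as $F\to f_{\e_\nu}$. We compose $F$ with the corresponding affine map, shrink $U_\nu$, and subtract a constant. After this we may assume that $F(0)=0$ and $\low F\in\cC$.

{\em Choice of scales.} Fix $\rho_\nu<1$ such that $\delta_{\rho_\nu}S$ lies in the interior of $U_\nu$. We pick one of the functions $F$, call it $F_\nu$, and write
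\[
F_\nu=f_{\e_\nu}+g_\nu+q_\nu,\qquad g_\nu=\low F_\nu\in\cC .
\]
We have $g_\nu\ne0$. Otherwise $d>2\omega$ would force the $2$-jet of $F_\nu$ at $0$ to vanish, and $0$ would be a degenerate critical point. So there is a unique $r_\nu>0$ with $\|g_\nu^{(r_\nu)}\|=1$, and
\begin{equation}\label{eq:decay}
\|g_\nu^{(r)}\|\le r_\nu/r\qquad(r\ge r_\nu).
\end{equation}
If $F_\nu$ is picked close enough to $f_{\e_\nu}$, then by \eqref{eq:outer}
\begin{equation}\label{eq:choice}
\|q_\nu\|_{C^d(U_\nu)}\le\frac1\nu,\qquad\frac{r_\nu}{\rho_\nu}\le\frac1\nu,\qquad s(p)R'_{F_\nu,p}(\rho_\nu)>0\ \text{ for all }p .
\end{equation}

{\em Passage to the limit.} The Taylor series of $q_\nu$ has no terms of weighted degree less than $d$. Let $|\alpha|\le2$ and expand $\p^\alpha q_\nu$ at $0$ with a remainder of order $d-|\alpha|$. For $x$ in a fixed compact set, $r\le1$ and $\delta_rx\in U_\nu$, this gives
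\[
|(\p^\alpha q_\nu)(\delta_rx)|\le C\nu^{-1}r^{d-\sum\omega_i\alpha_i},\qquad\text{that is,}\qquad|\p^\alpha q_\nu^{(r)}(x)|\le C\nu^{-1}.
\]
Consequently
\[
F_\nu^{(r)}=f_0+g_\nu^{(r)}+\e_\nu r^eh+q_\nu^{(r)}=f_0+g_\nu^{(r)}+o(1)
\]
in $C^2(S)$, uniformly for $r\le\rho_\nu$. Moreover, along a subsequence $F_\nu^{(r_\nu)}$ converges in $C^2_{\mathrm{loc}}(\R^n)$ to some $G\in f_0+\cC$ with $\|G-f_0\|=1$.

If $G$ has $N$ nondegenerate real critical points, then $F_\nu$ has at least $N$ critical points for large $\nu$, a contradiction. So $G$ reverses $N$ nodes. Fix a large $T$. By \eqref{eq:decay}, for large $\nu$ the ridges of $F_\nu$ are defined on all of $[Tr_\nu,\rho_\nu]$. At each reversed node,
\[
s(p)\,r_\nu^{1-d}R'_{F_\nu,p}(Tr_\nu)\longrightarrow s(p)R'_{G,p}(T)<0 .
\]
By \eqref{eq:choice} and the intermediate value theorem, $F_\nu$ has a critical point on each of $N$ disjoint ridges. This is again a contradiction.
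\end{proof}

\section{Smoothings of the Segre cubics}\label{sec:cubic}

Let $n=2j-1$ with $j\ge3$. We identify $\R^n$ with $E=\{x\in\R^{2j}\mid\sum x_i=0\}$, give all coordinates weight $1$, and take $d=3$, $e=0$. Put
\begin{align*}
f_0&=x_1^3+\dots+x_{2j}^3,\\
h&=(x_1+x_2)(x_1+x_3)\,x_4+\sum_{a=1}^3x_{a+3}\prod_{b\le3,\ b\ne a}(x_a-x_b).
\end{align*}
At a complex critical point of $f_0|_E$ all the $x_i^2$ agree. So these points are the multiples of the {\em balanced} sign vectors, those with $j$ entries $1$ and $j$ entries $-1$. We identify the nodes with these vectors. On them $h=4x_t$, and thus
\[
s(x)=x_{t},\qquad t=\begin{cases}a+3&\text{if $x_a$ differs from the other two of $x_1,x_2,x_3$,}\\4&\text{if $x_1=x_2=x_3$.}\end{cases}
\]
Only these signs are used below. For $j=3$ the shorter form $h$ of Example~\ref{ex:five} has the same signs, so the proofs cover that example.

\begin{lemma}\label{lem:segredisc}
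The pair $(f_0,h)$ is nodal, and $\{\varphi_\lambda\le0\}$ is a disc for small $\lambda>0$.
\end{lemma}

\begin{proof}
Since $\varphi_\lambda$ is odd, we may study $\{-\varphi_\lambda\le0\}$ instead.

{\em Critical points.} At a critical point of $f_0|_S$ we have $3x_i^2=\alpha+\beta x_i$ for all $i$. So the coordinates take exactly two values $a>b$, and $\beta=3(a+b)$. There is one such point $p_I$ for each nonempty proper subset $I\subset\{1,\dots,2j\}$, where $I$ is the set on which the larger value is taken. The tangent space of $S$ at $p_I$ consists of the vectors with zero sum on $I$ and on its complement $I^c$. The Hessian is the restriction of $\operatorname{diag}(6x_i-\beta)$, whose entries are $3(a-b)$ on $I$ and $-3(a-b)$ on $I^c$. Thus $p_I$ is a nondegenerate critical point of $-f_0|_S$ of index $|I|-1$. In particular the pair is nodal. The value $f_0(p_I)=|I|a(a^2-b^2)$ has the sign of $j-|I|$.

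{\em Trajectories.} By the equivariant Morse lemma \cite{Wasserman} and averaging, $-f_0|_S$ has a gradient-like vector field in the sense of \cite{Milnor} which is invariant under permutations of the coordinates. Its flow preserves the hyperplanes $\{x_i=x_k\}$, and hence the order of the coordinates. On the invariant sphere of dimension $|I|-1$ where the coordinates in $I^c$ agree, $p_I$ is a local maximum of $-f_0$. So the descending manifold of $p_I$ lies in this sphere, and therefore in
\[
D_I=\{x\in S\mid x_i\text{ is minimal exactly for }i\in I^c\}.
\]
Both the descending manifolds and the sets $D_I$ partition $S$, so they coincide. In the same way the ascending manifold of $p_J$ is the set where $x_i$ is maximal exactly for $i\in J$. A trajectory can thus descend from $p_I$ to $p_J$ only if $J\subset I$. If in addition $|I|=|J|+1$, the two manifolds meet in a single arc. They do so transversally, because the vectors constant on $I^c$ and the vectors constant on $J$ together span $E$.

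{\em Cancellation.} By Remark~\ref{rem:signs} we may take $h$ constant near each $p_I$. The same vector field is then gradient-like for $-\varphi_\lambda$. For any set $I$ let $t(I)\in\{4,5,6\}$ be the index $t$ of the sign vector which is positive exactly on $I$. It depends only on $I\cap\{1,2,3\}$. The critical points in $\{-\varphi_\lambda\le0\}$ correspond to the nonempty members of
\[
\mathcal I=\{I\mid |I|<j\}\cup\{I\mid |I|=j,\ t(I)\in I\}.
\]
This family is the disjoint union of the pairs $(J,J\cup\{t(J)\})$ with $|J|<j$ and $t(J)\notin J$. List the pairs by increasing $|J\cap\{1,2,3\}|$ and, when these numbers agree, by increasing $|J|$. In the resulting list every set comes after all of its proper subsets. The first pair is $(\emptyset,\{4\})$.

Any two linear orders refining inclusion differ by transpositions of adjacent incomparable sets. By the rearrangement theorem \cite[Theorem 4.1]{Milnor}, we may therefore change the function on $\{-\varphi_\lambda\le0\}$, keeping the vector field, so that the critical values increase along our list. The first critical point creates a disc. By the cancellation theorem \cite[Theorem 5.4]{Milnor}, each later pair adds a product cobordism.
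\end{proof}

\begin{lemma}\label{lem:segrecount}
Put $N=1$ for $j=3$ and $N=\binom{2j-8}{j-4}$ for $j\ge4$. Every linear or quadratic form $g\notin\cT$ on $E$ violates at least $N$ nodes.
\end{lemma}

\begin{proof}
Here $\cT=\{\sum c_ix_i^2\mid\sum c_i=0\}$.

Let $g=\sum_{a<b}c_{ab}x_ax_b+\sum c_ax_a^2$, and put $c_{ba}=c_{ab}$. Since $g$ is even and $s$ is odd, $g$ violates half of the nodes at which it is nonzero. Suppose that
\[
c_{ab}-c_{ab'}-c_{a'b}+c_{a'b'}\ne0
\]
for four distinct indices. Fix a balanced sign vector in the other $2j-4$ coordinates. Then $g$ is nonzero at one of its four completions with $x_a=-x_{a'}$ and $x_b=-x_{b'}$. This gives at least $\frac12\binom{2j-4}{j-2}\ge N$ violations. If all these expressions vanish, then $\gamma_a=\frac12(c_{ab}+c_{ab'}-c_{bb'})$ is independent of $b,b'$, and $c_{ab}=\gamma_a+\gamma_b$. Subtracting $(\sum\gamma_ax_a)(\sum x_a)$, we see that $g$ is diagonal on $E$. As $g\notin\cT$, it is nonzero at every node.

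Now let $g=\sum c_ix_i$ be linear. Extend the coefficients in \eqref{eq:relation} to an odd function $\kappa$ on the twenty balanced sign vectors $P\in\R^6$. For every balanced sign vector $x'\in\R^{2j-6}$ we have
\[
\sum_P\kappa(P)\,g(P,x')=0,\qquad\operatorname{sign}\kappa(P)=s(P,x').
\]
So $g$ violates one of the nodes $(P,x')$ unless it vanishes at all twenty. The latter requires $c_1=\dots=c_6$ and $\sum_{i>6}c_ix'_i=0$. This settles the case that $c_1,\dots,c_6$ are not all equal, and in particular the case $j=3$.

If $c_a\ne c_b$ for some $a,b>6$, then exchanging these two entries shows that $\sum_{i>6}c_ix'_i\ne0$ for at least $\binom{2j-8}{j-4}$ vectors $x'$. In the remaining case $g$ is a nonzero multiple of $x_1+\dots+x_6$. It takes the same nonzero value at the nodes beginning with $(1,1,1,1,-1,-1)$ and at those beginning with $(1,1,1,-1,1,-1)$. The two families have opposite signs $s$, and each has $\binom{2j-6}{j-4}\ge N$ members.
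\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $f_\e$ with small $\e>0$. By Lemma~\ref{lem:segredisc} and Proposition~\ref{prop:triv} it is topologically trivial and $C^2$-removable, and its Milnor number is finite, hence equal to $2^n$. By Lemmas~\ref{lem:segrecount} and~\ref{lem:ridge} and Proposition~\ref{prop:pers} it is $N$-fold $C^3$-persistent. The bound $N\ge2^{n-8}/\sqrt n$ is clear for $n=5,7$. For larger $n$ it follows from $\binom{2k}{k}\ge4^k/(2\sqrt k)$.
\end{proof}

\section{Counterexamples in four variables}\label{sec:four}

\subsection{The Chebyshev model}

Let $m\ge3$ be odd and let $V$ be the monic polynomial of degree $m$ with $V(2\cos\alpha)=2\cos m\alpha$. Let $A$ and $B$ be the zero sets of $V$ and $V'$. They interlace in $(-2,2)$, and $V^2=4$ on $B$. We number $A$ increasingly as $a_i$ with $|i|\le\frac{m-1}2$, so that $a_{-i}=-a_i$.

Give $x,y,z$ weight $1$ and $w$ weight $2$, and let $d=2m$. With the form $V(x,w)=w^{m/2}V(x/\sqrt w)$ we put
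\[
f_0=V(x,w)^2+V(y,w)^2+V(z,w)^2-4w^m .
\]
On $\{w\le0\}$ the form $f_0$ is positive away from the origin. The origin is also its only complex critical point with $w=0$. We therefore work in the slice $\{w=1\}$, which the maps $\delta_r$ identify with $S\cap\{w>0\}$. A form of degree $k$ is determined by its restriction to this slice, which is a polynomial in $(x,y,z)$ of degree at most $k$ and of the same parity as $k$.

The critical points of $f_0|_{w=1}$ are the points of $(A\cup B)^3$. They are nondegenerate, and a point with $k$ coordinates in $B$ has index $k$ and value $4(k-1)$. We regard $A^3$ as the vertex set of a cubic grid graph. Each point with exactly one coordinate in $B$ lies between two adjacent vertices, and we call it an {\em edge}: an $x$-edge if it lies in $B\times A\times A$, and so on. The edges are the nodes of $f_0$. Up to scaling they are also all of its nonzero complex critical points.

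A spanning tree of the grid is {\em symmetric} if it is invariant under $(x,y,z)\mapsto-(x,y,z)$. Given such a tree, put $s=-1$ on its edges and $s=1$ on all other edges. Interpolate $s$ by an even polynomial, and homogenise it to a form $h$ of even degree greater than $d$. Then $(f_0,h)$ is a nodal pair with signs $s$.

\begin{lemma}\label{lem:treedisc}
For every symmetric spanning tree, $\{\varphi_\lambda\le0\}$ is a disc for small $\lambda>0$.
\end{lemma}

\begin{proof}
We work in the slice and use Remark~\ref{rem:signs}. The domain is a compact sublevel set containing $m^3$ critical points of index $0$, the $m^3-1$ critical points of index $1$ given by the tree, and no others. It contains the segments of the tree, so it is connected. Thus it consists of $0$-handles joined by $1$-handles along a tree.
\end{proof}

\subsection{Polynomials on the grid}

Put $W=VV'$. Then $W'>0$ on $A$ and $W'<0$ on $B$, so the functionals
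\[
\bA q=\sum_{a\in A}\frac{q(a)}{W'(a)},\qquad\bB q=-\sum_{b\in B}\frac{q(b)}{W'(b)}
\]
have positive weights. By Lagrange interpolation on $A\cup B$,
\begin{equation}\label{eq:quad}
\bA q=\bB q\qquad\text{if }\deg q\le2m-3 .
\end{equation}
A subscript will indicate the variable on which a functional acts. The polynomials of low degree that vanish at the nodes of Chebyshev hypersurfaces are studied in \cite{DS}. We need the following version.

\begin{lemma}\label{lem:kernel}
\leavevmode
\begin{enumerate}
\item A polynomial $g(x,y)$ of degree at most $2m-3$ which vanishes on $(B\times A)\cup(A\times B)$ is zero.
\item Let $g(x,y,z)$ have degree at most $2m-1$ and vanish at all edges. Then $g|_{A^3}$ is a linear combination of $1,x,y,z,xyz$. It is constant if $\deg g\le2m-2$ and zero if $\deg g\le2m-3$. If $g|_{A^3}=0$, then $g$ is a linear combination of $W(x),W(y),W(z)$.
\end{enumerate}
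\end{lemma}

\begin{proof}
We begin with (2). Let $\pi_0,\dots,\pi_{m-1}$ be the orthonormal polynomials for $\bA$. By symmetry $\pi_1$ is a multiple of $x$. Write $g|_{A^3}=\sum c_{ijk}\pi_i(x)\pi_j(y)\pi_k(z)$. The polynomial $q(x)=\bA_y\bA_z\bigl(g\,\pi_j(y)\pi_k(z)\bigr)$ has degree at most $\deg g-j-k$ and vanishes on $B$. Hence $c_{ijk}=(\bA-\bB)(q\pi_i)$. By \eqref{eq:quad}, $c_{ijk}\ne0$ implies
\begin{equation}\label{eq:triangle}
i\ge j+k+2m-2-\deg g,
\end{equation}
and likewise with $i,j,k$ permuted. If $\deg g=2m-1$, adding two of these inequalities shows $i,j,k\le1$, and the permutations of $(1,1,0)$ are excluded. If $\deg g=2m-2$, only $(0,0,0)$ remains. For smaller degrees nothing remains.

Next, divide by $V$ in each variable:
\[
g=g_0+V(x)g_1+V(y)g_2+V(z)g_3 .
\]
Here $g_0$ has degree less than $m$ in each variable, and $g_1,g_2,g_3$ have total degree at most $m-1$. If $g|_{A^3}=0$, then $g_0=0$, and so $g_1$ vanishes on $B\times A\times A$. After subtraction of a constant multiple of $V'(x)$, the degrees of $g_1$ in $x,y,z$ are less than $|B|,|A|,|A|$. So $g_1$ equals that multiple. The same applies to $g_2$ and $g_3$.

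The same argument in two variables proves (1). Now \eqref{eq:triangle} requires both $i>j$ and $j>i$, so $g|_{A^2}=0$. Then $g$ is a combination of $W(x)$ and $W(y)$, and its degree forces $g=0$.
\end{proof}

\begin{lemma}\label{lem:layers}
Let $g(x,y,z)$ have degree at most $2m+K$, where $K\geq 0$. The following statements hold, also with the variables permuted.
\begin{enumerate}
\item The polynomial $(\bB_x\bA_y-\bA_x\bB_y)g$ in $z$ has degree at most $K+2$.
\item Suppose that $g$ vanishes at all $x$-edges and $y$-edges outside $L$ planes parallel to the $z$-axis. Then each function $g(x,y,\cdot)$ agrees on $A$ with a polynomial of degree at most $K+L+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:quad}, the functional in (1) annihilates $x^iy^j$ if $i,j\le2m-3$. This proves (1). For (2), take a divided difference in $z$ of order $K+L+3$ at points of $A$. It is a polynomial in $(x,y)$ of degree at most $2m-3-L$. Multiplied by the equations of the $L$ planes, it satisfies the hypothesis of Lemma~\ref{lem:kernel}(1). So all these divided differences vanish.
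\end{proof}

\subsection{A tree whose signs cannot be matched}

\begin{lemma}\label{lem:tree}
Fix $K\ge0$. For every large odd $m$ there is a symmetric spanning tree with the following property: if $\deg g\le2m+K$ and $sg\ge0$ at all edges, then $g$ vanishes at all edges.
\end{lemma}

\begin{proof}
Put $M=K+4$, and let $\sigma$ be a permutation of $A$ with $\sigma(-a)=-\sigma(a)$, to be chosen in Step 4. The tree consists of the following edges.
\begin{enumerate}
\item[(a)] In each layer $y=a_j$ with $|j|\le M$: all $x$-edges if $j$ is odd, and all $z$-edges if $j$ is even.
\item[(b)] The $y$-edges with $|y|<a_M$ and $z=\sigma(x)$.
\item[(c)] The $x$-edges with $y=z=0$.
\item[(d)] In the part $|y|>a_M$ of each layer $z=a_k$: all $x$-edges if $k$ is odd, and all $y$-edges if $k$ is even.
\item[(e)] For $|j|>M$ and odd $k$: the $z$-edge leading from $(0,a_j,a_k)$ towards $z=0$.
\end{enumerate}
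The lines in (a) partition the vertices with $|y|\le a_M$, and each of them meets exactly one of the $m$ columns in (b). This gives $m$ trees, which (c) joins into one. Each line in the $y$-direction in (d) meets this tree in a single vertex. Each line in the $x$-direction in (d) is attached by a single edge from (e). So we have a symmetric spanning tree.

Let $g$ be as in the statement. We will use that a polynomial of degree at most $k$ whose signs alternate weakly at $k+2$ points is zero.

{\em Step 1.} Put $J=\bB_x\bA_z-\bA_x\bB_z$. By Lemma~\ref{lem:layers}(1), $Jg$ is a polynomial in $y$ of degree at most $K+2$. For $1\le|j|\le M$, all terms of the sum $(-1)^j(Jg)(a_j)$ are nonnegative. Hence $Jg=0$, and $g$ vanishes at the $x$-edges and $z$-edges of these $2M$ layers. The polynomials $J(x^2g)$ and $J(z^2g)$ have degree at most $K+4<2M$ and vanish in these layers. So they are zero as well.

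{\em Step 2.} Let $\Pi(y)$ be the product of the $4M+1$ factors $y-t$ with $t\in A\cup B$, $|t|\le a_M$. The polynomial $(\bB_x\bA_y-\bA_x\bB_y)(\Pi^2g)$ in $z$ has degree at most $K+8M+4$. By (d), each term of its value at $a_k$ is zero or has the sign $(-1)^k$. For $m\ge K+8M+6$ the polynomial therefore vanishes, and $g$ vanishes at all $x$-edges and $y$-edges with $|y|>a_M$.

{\em Step 3.} In a layer $y=a_j$ with $|j|>M$, the identity $J(x^2g)=0$ now shows that $g$ vanishes at the $z$-edges with $x\ne0$, since none of them belongs to the tree. In the layer $y=0$, the identity $J(z^2g)=0$ shows that $g$ vanishes at the $x$-edges and $z$-edges with $z\ne0$. So $g$ vanishes at all $x$-edges and $z$-edges outside the planes $x=0$ and $z=0$. By Lemma~\ref{lem:layers}(2), each $g(x,\cdot,z)$ agrees on $A$ with a polynomial of degree at most $K+4$. Together with Step 1, this shows that $g$ vanishes at all $x$-edges and $z$-edges.

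{\em Step 4.} There remain the edges in the $2M$ planes $y=b$ with $b\in B$, $|b|<a_M$. These planes are parallel to both the $z$-axis and the $x$-axis. Apply Lemma~\ref{lem:layers}(2) in these two directions. It shows that on each of the planes $g$ agrees on $A\times A$ with a polynomial $\gamma(x,z)$ of degree at most $K+2M+2$ in each variable. We have $\gamma\le0$ on the graph of $\sigma$ and $\gamma\ge0$ on the rest of $A\times A$.

The space $\Gamma$ of polynomials with these degree bounds does not depend on $m$. Choose a finite set $\Sigma\subset(-2,2)^2$ on which no nonzero element of $\Gamma$ vanishes identically. We can arrange that the coordinates of its points are nonzero and have distinct absolute values. As $m\to\infty$, the set $A$ becomes dense in $[-2,2]$. So for large $m$ we can choose $\sigma$ such that, for each point of $\Sigma$, the graph of $\sigma$ contains a nearest grid point. The neighbours of such a grid point are not on the graph.

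Suppose that for infinitely many $m$ some $\gamma\in\Gamma$ of norm $1$ satisfied the sign conditions. A limit of these polynomials would be both nonpositive and nonnegative on $\Sigma$, which is impossible. Hence $\gamma=0$ for large $m$.
\end{proof}

\begin{corollary}\label{cor:tree}
Fix $N\ge1$. For every large odd $m$ there is a symmetric spanning tree such that each form of degree less than $2m$ violates at least $N$ edges or vanishes at all edges.
\end{corollary}

\begin{proof}
Take the tree of Lemma~\ref{lem:tree} for $K=2N$. Suppose that $g$, restricted to $w=1$, violates fewer than $N$ edges. Multiply $g$ by the squared distances from these edges and apply the lemma. This shows that $g$ vanishes at all other edges. Suppose that it does not vanish at some edge, say an $x$-edge. Multiplication by fewer than $N$ affine functions then gives a polynomial of degree less than $2m+N$ which is nonzero at exactly one point of $B\times A\times A$. The product of the divided differences over $B$, $A$ and $A$ does not annihilate this polynomial, so its degree is at least $3m-4$. This is impossible for $m\ge N+4$.
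\end{proof}

\subsection{The exceptional deformation}

The term $xyz$ in Lemma~\ref{lem:kernel} does not come from a change of coordinates. We account for it with the generalised Chebyshev polynomials \cite{HW} of the root system $D_4$. Polynomials of this kind, for the root system $A_2$, were used by Chmutov to construct nodal surfaces \cite{Chmutov}.

\begin{lemma}\label{lem:D4}
There is a polynomial $G\in f_0+\cP$ with the following properties.
\begin{enumerate}
\item Its component $g_*$ of degree $2m-1$ vanishes at all edges and equals $4m\,xyz$ on $A^3$.
\item For each node $p$ there is a curve of real critical points of $G$ which tends to infinity and whose projection to $S$ tends to $p$.
\item The number of nondegenerate real critical points of $G$ tends to infinity with $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\chi=(x,y,z,w)\colon\C^4\to\C^4$ by summing $\exp\langle\nu,\theta\rangle$ over the Weyl orbits of the four fundamental weights of $D_4$. For $x$ the orbit consists of the vectors $\pm e_i$, and for $w$ of the roots $\pm e_i\pm e_k$. For $y$ and $z$ it consists of the vectors $\frac12(\pm1,\pm1,\pm1,\pm1)$ with an even and an odd number of minus signs, respectively. Every Weyl-invariant integer combination of exponentials of weights is an integer polynomial in these four sums \cite[Ch.~VI, \S3, no.~4]{Bourbaki}. So there is a real polynomial $G$ with
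\[
G(\chi(\theta))=Q(\chi(m\theta)),\qquad Q=x^2+y^2+z^2-4w .
\]
Its constant term plays no role and is dropped at the end.

Substitute $\theta=(\log r+\ii\alpha,\log r-\ii\alpha,\ii(\beta+\gamma),\ii(\beta-\gamma))$, and put $\zeta=r+r^{-1}$ and $(a,b,c)=(2\cos\alpha,2\cos\beta,2\cos\gamma)$. Then
\begin{align}
\chi&=\bigl(\zeta a+bc,\ \zeta b+ca,\ \zeta c+ab,\ \zeta^2+\zeta abc+a^2+b^2+c^2-8\bigr),\notag\\
Q\circ\chi&=(\zeta^2-4)(a^2+b^2+c^2-4)+2\zeta abc+a^2b^2+b^2c^2+c^2a^2+16 .\label{eq:Q}
\end{align}
We obtain $G\circ\chi$ from \eqref{eq:Q} by replacing $\zeta,a,b,c$ with $r^m+r^{-m},V(a),V(b),V(c)$. As $r\to\infty$,
\begin{align*}
\delta_{1/r}\chi&=(a,b,c,1)+r^{-1}(bc,ca,ab,abc)+O(r^{-2}),\\
G^{(r)}(\delta_{1/r}\chi)&=f_0(a,b,c,1)+O(r^{-m})
\end{align*}
for all $(a,b,c)\in(-2,2)^3$. Hence the top component of $G$ is $f_0$, and on $\{w=1\}$
\[
g_*=-(yz\,\p_x+zx\,\p_y+xy\,\p_z+xyz\,\p_w)f_0 .
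\]
The gradient of $f_0$ is zero at the edges and equals $(0,0,0,-4m)$ at the vertices. This proves (1).

Let $(a,b,c)$ be an edge, say with $V(a)=\pm2$ and $V'(a)=V(b)=V(c)=0$. By \eqref{eq:Q}, $(r,a,b,c)$ is a critical point of $G\circ\chi$ for every $r$. The Jacobian determinant of $(r,a,b,c)\mapsto\chi$ is $\pm2r^4+O(r^3)$. So for large $r$ the image is a critical point of $G$. This proves (2).

Expanding the squares gives $Q\circ\chi=24+2w+\sum\exp\langle2\nu,\theta\rangle$, where $\nu$ runs through the $24$ weights that occur in $x,y,z$. For $\vartheta\in\R^4$ the function $Q(\chi(\ii\vartheta))$ is therefore a positive combination of cosines whose frequencies are integer vectors spanning $\R^4$. It has a nondegenerate maximum at each point of $2\pi\Z^4$. The map $\vartheta\mapsto\chi(\ii\vartheta)$ is real, because each orbit is invariant under $\nu\mapsto-\nu$. Its Jacobian is analytic and not identically zero, so it embeds some open ball, which does not depend on $m$. Each point of $\frac{2\pi}m\Z^4$ in this ball gives a nondegenerate local maximum of $G$. This proves (3).
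\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $n=4$. Choose an odd $m>l$ so large that Corollary~\ref{cor:tree} applies and that $G$ has at least $N$ nondegenerate real critical points. Let $h$ belong to the tree of that corollary. By Lemma~\ref{lem:treedisc} and Proposition~\ref{prop:triv}, for small $\e>0$ the germ $f_\e$ has finite Milnor number and is topologically trivial and $C^l$-removable. It remains to check the hypothesis of Proposition~\ref{prop:pers}.

Let $\cK\subset\cP$ be spanned by the forms that vanish at all edges. The space $\cT$ is spanned by the four partial derivatives of $f_0$ and by $x\p_wf_0$, $y\p_wf_0$, $z\p_wf_0$. On the slice we have $\p_xf_0=2W(x)$, and on $A^3$ we have $\p_wf_0=-4m$. Forms of degree $2m-1$ restrict to odd polynomials. So Lemmas~\ref{lem:kernel}(2) and~\ref{lem:D4}(1) give
\[
\cK=\cT\oplus\R g_* .
\]
In particular, $\cK$ is spanned by $\p_wf_0$ in degree $2m-2$ and is zero in lower degrees. Choose a graded complement $\cC_0$ of $\cK$ in $\cP$ and put $\cC=\cC_0\oplus\R g_*$.

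After translating $w$ and subtracting a constant, we may assume that $G-f_0-g_*\in\cC_0$. This does not affect the properties in Lemma~\ref{lem:D4}. Put $G_t=t^{2m}G\circ\delta_{1/t}$ for real $t\ne0$, and $G_0=f_0$. Then $G_t\in f_0+tg_*+\cC_0$. Every $G_t$ has property (2) of Lemma~\ref{lem:D4}, since $\delta_{-1}$ permutes the nodes. Far from the origin these critical curves are the ridges of $G_t$, so its ridge functions are constant for large $r$.

Every element of $f_0+\cC$ has the form $G_t+g$ with $g\in\cC_0$. If $g\ne0$, its top component does not lie in $\cK$. Then $G_t+g$ reverses at least $N$ nodes, by Corollary~\ref{cor:tree} and Lemma~\ref{lem:ridge}. If $g=0$ and $t\ne0$, then $G_t$ has at least $N$ nondegenerate real critical points. By Proposition~\ref{prop:pers}, $f_\e$ is $N$-fold $C^{2m}$-persistent for small $\e>0$.

For $n>4$ take $f_\e(v)+|\xi|^2$ with $v\in\R^4$ and $\xi\in\R^{n-4}$. The Milnor number is unchanged, and triviality and removability are inherited. Let $F$ be $C^{2m+1}$-close to this function. Near $0$ the equation $\p_\xi F=0$ has a $C^{2m}$-small solution $\xi(v)$. The function $F(v,\xi(v))$ is $C^{2m}$-close to $f_\e$. Its critical points give critical points of $F$, and degenerate ones give degenerate ones. So persistence is inherited too.
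\end{proof}

\section[Conclusion and applications]{Concluding remarks and application to Lagrangian intersections and symplectic maps}\label{sec:concl}

\subsection{Lagrangian contact problems}

A function $f$ generates the contact problem $(X,\Lambda,0)$ in $T^*\R^n$, where $X$ is the zero section and $\Lambda$ is the graph of $\dd f$. By \cite{Offen}, the contact type determines $f$ up to stable right equivalence. Near $0$, the Lagrangian submanifolds that are $C^l$-close to $\Lambda$, for $l\geq1$, are the graphs of $\dd F$ with $F$ close to $f$ in $C^{l+1}$. Their transversal intersections with $X$ are the nondegenerate critical points of $F$. Theorems~\ref{thm:A} and~\ref{thm:B} thus translate as follows.

\begin{corollary}
For all $n\ge4$ and $N\ge1$ there is an isolated intersection of two algebraic Lagrangian submanifolds $X,\Lambda\subset\R^{2n}$ with the following properties.
\begin{itemize}
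\item It can be removed by arbitrarily $C^1$-small Lagrangian perturbations of $\Lambda$.
\item Every sufficiently $C^\infty$-small Lagrangian perturbation of $\Lambda$ still meets $X$ nearby, and does so in at least $N$ points if it is transversal to $X$.
\end{itemize}
For odd $n\ge5$ and $N=\lceil2^{n-8}/\sqrt n\,\rceil$, one can take $\Lambda$ to be the graph of a quadratic map and replace $C^\infty$ by $C^2$.
\end{corollary}

So the least number of intersection points in an unfolding is an invariant of the contact type which is not determined by the local Morse homology, nor even by the topological type of the generating function.

\subsection{Boundary value problems for symplectic maps}

\begin{example}[periodic boundary conditions]
Let $n=2k\ge4$, and write the variables of a function $f$ from the proof of Theorem~\ref{thm:A} as $(q,P)\in\R^k\times\R^k$. The Hessian of $f$ at $0$ is diagonal, so the equations
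\[
p=P+\p_qf(q,P),\qquad Q=q+\p_Pf(q,P)
\]
define a germ of an analytic symplectic map $(q,p)\mapsto(Q,P)$. Nearby symplectic maps arise in the same way from nearby functions. Their fixed points are the critical points of these functions, and the two notions of nondegeneracy agree. Thus the origin is an isolated fixed point which $C^1$-small symplectic perturbations can destroy. Nevertheless, every smooth family of symplectic maps through this germ has fixed points near $0$ for all small parameter values. It has at least $N$ of them whenever they are all nondegenerate.

In the plane this cannot happen for an analytic generating function of finite Milnor number. There a removable critical point has index zero and is therefore topologically trivial, so Theorem~\ref{thm:GZ} applies.
\end{example}

\begin{remark}\label{rem:three}
For germs of finite Milnor number, the only dimension in which Herman's question remains open is $n=3$. Our method meets a natural limit there. The nodes of a plane curve of degree $d$ impose independent conditions on forms of degree $d-2$, so every choice of signs is matched by a perturbation of lower degree.
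\end{remark}

\end{document}
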